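\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Arnold diffusion in the d'Alembert problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An axisymmetric planet of oblateness $\eps$ moves on a Keplerian ellipse under the gravitational torque of its star. Chierchia and Gallavotti (1994) claimed that near a day/year resonance its obliquity can change by an amount independent of $\eps$, but their proof relied on a splitting estimate that turned out to be false. We prove that such a drift occurs for fixed eccentricity and every sufficiently small $\eps$. It takes place along each resonance $m:1$, $m\ge2$, within the time $\exp(C/\sqrt\eps)$. If the eccentricity and the nutation angle are small, the obliquity crosses any prescribed compact subinterval of $(0,\pi/2)$. For small nutation angles there is a drift of order one at every eccentricity outside a discrete subset of $(0,1)$. The splitting of the separatrices is exponentially small and is governed by a Stokes constant. We show that this constant cannot vanish when the Fourier coefficients of the forcing are nonnegative and the first one is positive, and we reduce the Keplerian forcing to this case by a complex shift of time. No step of the proof uses a computer.
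\end{abstract}

\section{Introduction}

The axis of an oblate planet precesses under the torque of its star, and the method of averaging predicts that the obliquity has no secular change. Chierchia and Gallavotti~\cite{CG94} proposed that this prediction eventually fails near a resonance between the day and the year, through the mechanism of Arnold~\cite{Arnold}. Their argument used a lower bound for the splitting of separatrices that was later withdrawn~\cite{CG98}. The attempts to repair it produced the theory of systems with three time scales~\cite{GGM99,GGM00}. They also led to Gallavotti's problem~\cite{Gal98} on a pendulum with a fast forcing that is not small, which Gulkanov~\cite{Gul} has recently solved. In this paper we return to the planetary model itself and prove the drift (Theorems~\ref{thm:small} and~\ref{thm:all}). The eccentricity is kept fixed, so the oblateness is the only parameter that tends to zero.

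\subsection{The d'Alembert problem}

The center of mass of a rigid axisymmetric planet moves on a Keplerian ellipse of eccentricity $\mu\in(0,1)$. We choose units in which the semimajor axis, the mean motion and the equatorial moment of inertia equal one, and we write the polar moment as $1+\frac23\eps$ with $\eps>0$. The mean anomaly is $\theta=t$, the true anomaly is $f(\theta)$, and the distance to the star is $\rho(\theta)$.

Let $G$ be the length of the angular momentum. The \emph{obliquity} $I$ is the angle between the angular momentum and the normal to the orbit. The \emph{nutation angle} $\vartheta$ is the angle between the angular momentum and the symmetry axis. Put $y=G\cos I$ and $L=G\cos\vartheta$. The Andoyer angle conjugate to $y$ is the longitude $x$ of the equinox, counted from the perihelion. The angle $\varphi$ conjugate to $G$ measures the rotation of the symmetry axis around the angular momentum. The quantity $L$ is a first integral. D'Alembert's model retains the quadrupole term of the potential (see~\cite{Gal93,BC05}), and its Hamiltonian is
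\begin{equation}\label{eq:dA}
\begin{gathered}
H=\frac{G^2}2+\frac{\eps}{\rho(\theta)^3}
\Bigl[\sin\vartheta\,(\sin\varphi\cos\psi-\cos I\cos\varphi\sin\psi)-\cos\vartheta\sin I\sin\psi\Bigr]^2,\\
\psi=f(\theta)-x .
\end{gathered}
\end{equation}
The bracket is the cosine of the angle between the symmetry axis and the radius vector. We make no truncation in the eccentricity.

For $\eps=0$ the actions $G$ and $y$ are constant and there is no hyperbolicity, so the system is a priori stable. The resonance $m:1$ is the line $G=m$, where $m\ge2$ is an integer. We write $L=m\cos J$ with $0<J<\pi/2$. Thus $J$ is the nutation angle at the resonance.

\begin{definition}
Fix $m$, $J$ and $\mu$. We call $[I_1,I_2]\subset(0,\pi)$ a \emph{drift interval} if there are $C,\eps_0>0$ such that for \emph{every} $\eps\in(0,\eps_0)$ the system~\eqref{eq:dA} has a solution with
\[
I(0)<I_1,\qquad I(T)>I_2,\qquad \sup_{0\le t\le T}|G(t)-m|\le C\sqrt\eps,\qquad 0<T\le e^{C/\sqrt\eps}.
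\]
\end{definition}

The system is reversible, so a drift interval is also crossed in the opposite direction.

\subsection{Main results}

The first theorem concerns small eccentricities, and the second one concerns arbitrary eccentricities.

\begin{mainthm}[small eccentricity]\label{thm:small}
Let $m\ge2$ and $0<J<\pi/2$, with $\sin^2J\ne\frac23$ if $m\ge3$. There is a finite set $\cF\subset(0,\pi)$ such that every compact interval in $(0,\pi)\setminus\cF$ is a drift interval for all sufficiently small $\mu>0$. If $m\ge3$, then $\cF=\{\pi/2\}$. If $m=2$, then any given compact subset of $(0,\pi)\setminus\{\pi/2\}$ is disjoint from $\cF$ when $J$ is small enough.
\end{mainthm}

Thus an almost upright planet can be tilted almost onto its side, however small its oblateness. The resonance $m=2$ is the one studied in~\cite{CG94}. For it the set $\cF$ is given explicitly in Section~\ref{ss:proof1}. Below, a subset of an open interval is called discrete if it has no accumulation point in that interval.

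\begin{mainthm}[arbitrary eccentricity]\label{thm:all}
Let $m\ge2$. For every $\mu$ outside a discrete subset of $(0,1)$ there is a discrete set $\cF_\mu\subset(0,\pi)$ such that every compact interval in $(0,\pi)\setminus\cF_\mu$ is a drift interval for all sufficiently small $J>0$.
\end{mainthm}

In both theorems $\mu$ and $J$ are fixed before $\eps$ tends to zero. The regime $\mu=\eps^c$ of~\cite{CG94} is not covered (see Section~\ref{sec:discussion}).

The theorems follow from a criterion for a class of systems with three time scales (Proposition~\ref{prop:main}). Its main hypothesis involves the equation
\begin{equation}\label{eq:inner}
\dot\zeta^2-\zeta\ddot\zeta=g(\theta),\qquad\dot\theta=1,
\end{equation}
called the inner equation. Here $g=\sum_ng^{[n]}e^{in\theta}$ is a \emph{profile}, by which we mean a function of mean one that is holomorphic in a strip around the real axis and not necessarily real. Equation~\eqref{eq:inner} has two distinguished invariant surfaces. Their exponentially small distance is measured by the first Stokes constant $\chi[g]$, defined in Lemma~\ref{lem:chi}.

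\begin{mainthm}[nonvanishing of the Stokes constant]\label{thm:stokes}
If $g^{[n]}\ge0$ for all $n$ and $g^{[1]}>0$, then $\chi[g]\ne0$.
\end{mainthm}

\subsection{The mechanism of the drift}

Put $h=\sqrt\eps$. Near the resonance the planet revolves with frequency one, the resonant angle moves like a pendulum with frequency of order $h$, and the equinox precesses with frequency of order $h^2$. The averaged energy is an adiabatic invariant, and the obliquity can drift only if this invariant does.

The area under the separatrix of the pendulum depends on the equinox. Where this area is stationary, there are orbits that leave the unstable position of the pendulum, make one turn and come back. Such a turn changes the averaged energy by an amount $e^{-a/h}$, up to a power of $h$, with a sign that depends on the phase of the year. In the unstable position itself the averaged energy is conserved far more accurately. The planet can therefore wait there for a favorable phase, make a turn, and wait again.

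The difficulty is to show that the change in one turn is not smaller than $h^Ce^{-a/h}$. The fast terms of~\eqref{eq:dA} are as large as the pendulum potential, so there is no parameter in which to expand, and the Melnikov method does not apply.

\subsection{Relation to known results}

\paragraph{The planetary model.} The statement of~\cite{CG94} concerns $m=2$ and $\mu=\eps^c$, with the potential truncated at second order in $\mu$. A short formulation is in~\cite{Gal93}. The corrected splitting estimate is proved in~\cite{GGM99}, where it is stressed that the application to the planet is not thereby restored. Diffusion has been proved for model systems with three time scales~\cite{GGM00,BB02,Procesi}, and the review~\cite{Mas} discusses a simplification of the planetary model in which a term is dropped. Biasco and Chierchia~\cite{BC05} proved that the resonant model is stable for exponentially long times. The paper~\cite{Gul} computes the splitting for a pendulum driven by two clocks, with a fast term of order one and a dependence on the slow angle that is a high power of the small parameter. It does not construct drifting orbits.

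\paragraph{Diffusion in celestial mechanics.} Drift has been established in several versions of the three- and four-body problems, analytically~\cite{DKRS,CFG} or with the help of a computer~\cite{FGKR,CapG}. The closest result is due to Guardia, Paradela and Seara~\cite{GPS}, who construct transition chains with exponentially small splitting in the restricted three-body problem. There the invariant cylinder is filled with periodic orbits and the eccentricity tends to zero with the small parameter.

\paragraph{Methods.} The use of an inner equation goes back to Lazutkin~\cite{Laz}. Equation~\eqref{eq:inner} is Gelfreich's reference system~\cite{Gel97} in the form used in~\cite{Gul}. See also~\cite{Bal06,BFGS}. The transport equation for the difference of generating functions is due to Sauzin~\cite{Sau}, and we straighten it on a vertical segment as in~\cite{Gul}. Positivity of a Borel transform was used for the H\'enon map in~\cite{GS01}. In~\cite{Gul} it was applied to the response of the Stokes constant at backgrounds without a first harmonic, and our convolution equation~\eqref{eq:conv} appears there for a particular background. That the dynamics on the cylinder is integrable to an accuracy much better than the splitting was observed in~\cite{GGM00}. Our construction of orbits is a quantitative variant of the arguments that combine inner and homoclinic dynamics~\cite{GLS,GT}.

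\paragraph{What is new.} As far as we know, Theorems~\ref{thm:small}--\ref{thm:stokes} and Proposition~\ref{prop:main} are new. So is the lower bound for the splitting in a system where neither the fast forcing nor the coupling to the slow degree of freedom is small (Proposition~\ref{prop:split}). The proofs do not rely on the theorems of the papers just cited.

\subsection{Structure of the paper}

Section~\ref{sec:res} states the criterion, and Section~\ref{sec:outline} outlines its proof, which occupies Sections~\ref{sec:man}--\ref{sec:drift}. Theorem~\ref{thm:stokes} is proved in Section~\ref{sec:inner}, and Theorems~\ref{thm:small} and~\ref{thm:all} in Section~\ref{sec:verify}. Section~\ref{sec:discussion} lists what remains open.

\section{The resonant problem}\label{sec:res}

\subsection{Hypotheses and the proposition on the drift}

The canonical change $G=m+p$, $\varphi=q+m\theta$ brings~\eqref{eq:dA} to the form
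\begin{equation}\label{eq:H}
H=\tfrac12p^2+h^2V(p,q,x,y,\theta),\qquad\dot\theta=1,
\end{equation}
with momenta $p,y$ and angles $q,x$. Up to the end of Section~\ref{sec:drift}, $V$ is any function with the following properties. It is real analytic for $p$ near zero, $y$ in an interval and $(q,x,\theta)\in\TT^3$. It is a trigonometric polynomial of degree two in $q$. It is invariant under $(q,x,\theta)\mapsto(-q,-x,-\theta)$, so that the system is reversible.

We write $\av\cdot$ for the mean in $\theta$, put $\bar V=\av V|_{p=0}$, and denote by $V^{[-2]}$ the coefficient of $e^{-2iq}$ in $V$. We make five hypotheses.
\begin{itemize}
\item[(H1)] For $(x,y)$ in an open annulus symmetric under $x\mapsto-x$, the function $\bar V$ attains its maximum $U(x,y)$ over $q$ at a single point $q_*(x,y)\in\TT$, and $\lambda^2=-\bar V_{qq}(q_*)>0$. We take $\lambda>0$.
\item[(H2)] $U_y\ne0$, and the annulus is the union of level curves $y=y_0(x,\nu)$ of $U$. Here $\nu$ is the frequency of the Hamiltonian flow of $U$ on the curve and ranges over an open interval $\mathcal N$. The function $y_0$ is analytic and $\partial_\nu y_0\ne0$.
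\end{itemize}
On such a curve put
\[
\cE(\nu)=U,\qquad P_\nu(q,x)=\sqrt{2(U-\bar V)},\qquad\cA_\nu(x)=\int_{q_*}^{q_*+2\pi}P_\nu\,dq .
\]
We continue $P_\nu$ analytically from the interval $q_*<q<q_*+2\pi$. Note that $\nu\neq0$ and $\cE'=U_y\partial_\nu y_0\ne0$. The remaining hypotheses are required for every $\nu\in\mathcal N$.
\begin{itemize}
\item[(H3)] $\cA_\nu''(0)\ne0$.
\item[(H4)] At $x=0$, $y=y_0(0,\nu)$ we have $\bar V=\mathrm{const}+A_1\cos q-A_2\cos2q$ with $0<4A_2<A_1$.
\item[(H5)] Near $(p,x,y)=(0,0,y_0(0,\nu))$ there are holomorphic functions $\Phi(p,y)$ and $\Gamma$ with
\[
V^{[-2]}=e^{-2i\Phi_p}\,\Gamma(x+\Phi_y,\theta).
\]
If $\tilde x_\nu=\Phi_y(0,y_0(0,\nu))$, then the profile $g_\nu=\Gamma(\tilde x_\nu,\cdot)/\av{\Gamma(\tilde x_\nu,\cdot)}$ satisfies $\chi[g_\nu]\ne0$.
\end{itemize}
The denominator in (H5) is nonzero because $A_2\ne0$.

By (H4), at $x=0$ we have $\lambda^2=A_1-4A_2$, and the separatrix $q^0(\tau)$ with $q^0(0)=\pi$ is given by
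\begin{equation}\label{eq:sep}
e^{iq^0}=\frac{Y-i}{Y+i},\qquad\psi_0:=\frac{dq^0}{d\tau}=P_\nu(q^0,0)=\frac{2Y'}{1+Y^2},\qquad Y=\frac{\sqrt{A_1}}\lambda\sinh\lambda\tau .
\end{equation}
In the strip $|\Im\tau|<\pi/(2\lambda)$ the function $\psi_0$ has no zeros. Its only singularities there are simple poles at $\pm ia$, where
\[
a=a(\nu)=\lambda^{-1}\arcsin\bigl(\lambda/\sqrt{A_1}\bigr)<\pi/(2\lambda).
\]
The function $e^{\mp iq^0}$ has a simple pole at $\pm ia$.

\begin{proposition}\label{prop:main}
Assume \textup{(H1)--(H5)}. Let $[\nu_1,\nu_2]\subset\mathcal N$, and let $a_*$ be the maximum of $a(\nu)$ on this interval. There is $C$ such that for every sufficiently small $h>0$ the system~\eqref{eq:H} has a solution with $|p|\le Ch$ that passes from the $Ch$-neighborhood of the curve $y=y_0(x,\nu_1)$ to that of the curve $y=y_0(x,\nu_2)$ in a time $T\le h^{-C}e^{a_*/h}$.
\end{proposition}

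\subsection{Conventions}

The frequency $\nu$ ranges over a compact interval slightly larger than $[\nu_1,\nu_2]$, and $3\lambda_0$ is the minimum of $\lambda$ on the corresponding annulus. Constants do not depend on $h$ and $\nu$, and a domain is called \emph{fixed} if its size does not. We narrow fixed complex domains, such as the strip $\TT_\sigma=\{|\Im\theta|<\sigma\}$, finitely many times without renaming them. A quantity is \emph{negligible} if it is $O(\exp(-ch^{-3/2}))$ for some $c>0$. It remains negligible after multiplication by $e^{C/h}$.

We often use the following standard fact.

\begin{lemma}\label{lem:fix}
A holomorphic map from the open unit ball of a complex Banach space into the ball of radius $\frac14$ has a unique fixed point. If the map is holomorphic in parameters, so is the fixed point.
\end{lemma}

\begin{proof}
By Cauchy's inequality the derivative has norm at most $\frac13$ on the smaller ball.
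\end{proof}

\section{Outline of the proof}\label{sec:outline}

In Section~\ref{sec:man} we show that for each real $\nu$ a negligible change of the Hamiltonian produces an analytic invariant torus with frequencies $(h^2\nu,1)$. No arithmetic condition is needed. We continue its stable and unstable manifolds to within a bounded number of fast periods of the singularities $\pm ia$.

The difference $D$ of their generating functions is constant along a vector field. In Section~\ref{sec:straight} we construct cylinders of length about $2a/h$ on which $D$ is a holomorphic function of one variable. The size of $D$ near the end of a cylinder then determines its oscillation on the real middle circle. As $h\to0$, the end of the cylinder is described by the inner equation, which we study in Section~\ref{sec:inner}. A compactness argument gives the lower bound for the oscillation (Section~\ref{sec:split}).

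In Section~\ref{sec:drift} we return to the true Hamiltonian and follow a short curve through a sequence of turns of the pendulum. Each waiting time is chosen after the preceding turn, so errors do not accumulate.

\section{Tori and their invariant manifolds}\label{sec:man}

\subsection{One step of averaging}

Put $\mathsf s=he^{|\Im q|}$. Consider the complex domain $\mathsf s\le\mathsf s_0$, $|p|\le M\mathsf s$, with $M$ large, $\mathsf s_0$ small, and $(x,y,\theta)$ in a fixed neighborhood of the real domain. There $h^2V=O(\mathsf s^2)$. Let $S_0(q,x,y,\theta)$ be the primitive in $\theta$, with zero mean, of $h^2(V|_{p=0}-\bar V)$. Let $\phi^t$ be the Hamiltonian flow of $S_0$ at frozen $\theta$. The map $\phi^1$ preserves $q$ and moves $p,x,y$ by $O(\mathsf s^2)$. It is real and commutes with the reversor, since $S_0$ is odd. In the new variables the Hamiltonian is $H\circ\phi^1-\int_0^1\partial_\theta S_0\circ\phi^t\,dt$, that is,
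\begin{equation}\label{eq:Hav}
H=\tfrac12p^2+h^2\bar V(q,x,y)+O(\mathsf s^3).
\end{equation}
We keep the old letters for the new variables. By Cauchy's inequality the derivative of the remainder is $O(\mathsf s^2)$ with respect to $p$ and $O(\mathsf s^3)$ with respect to the other variables.

Let $(\hat\alpha,\hat\nu)$ be the coordinates on the annulus in which the flow of $U$ is $\hat\alpha\mapsto\hat\alpha+\hat\nu t$ and $\hat\alpha=0$ at $x=0$. Put
\[
\xi=p/h+\lambda(q-q_*),\qquad\eta=p/h-\lambda(q-q_*).
\]
With $\varsigma=|\xi|+|\eta|$, the equations of motion near $\xi=\eta=0$ are
\begin{equation}\label{eq:loc}
\begin{aligned}
\dot\xi&=h\bigl(\lambda\xi+O(\varsigma^2+h)\bigr),&\dot{\hat\alpha}&=h^2\bigl(\hat\nu+O(\varsigma+h)\bigr),\\
\dot\eta&=h\bigl(-\lambda\eta+O(\varsigma^2+h)\bigr),&\dot{\hat\nu}&=h^2O(\varsigma+h).
\end{aligned}
\end{equation}
The reversor exchanges $\xi$ with $\eta$ and changes the signs of $\hat\alpha$ and $\theta$. In the time $ht$ our system is $O(h)$-close to the \emph{frozen system}, which is the pendulum with potential $\bar V$ and constant $(x,y)$.

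\subsection{Tori}

\begin{lemma}\label{lem:tori}
There are a torus $K_\nu(\alpha,\theta)$ and a negligible function $R_\nu$ such that the curves $K_\nu(\alpha+h^2\nu t,\theta+t)$ are solutions for the Hamiltonian $H_\nu=H+R_\nu$. In the coordinates of~\eqref{eq:loc}, $K_\nu=(0,0,\alpha,\nu)+O(h)$. The torus is holomorphic in $(\alpha,\theta,\nu)$ on a fixed domain, and $R_\nu$ is holomorphic in $\nu$ and on the domain of~\eqref{eq:Hav}. Both are real and respect the reversor. The function $R_\nu$ may be multivalued in $x$, but its vector field is single-valued.
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate torus.} Write $K_\nu=(0,0,\alpha,\nu)+k$ and $\mathsf L=h^2\nu\partial_\alpha+\partial_\theta$. The invariance equation $\mathsf Lk=\mathsf R(k)$ reads
\[
\mathsf Lk_1=h(\lambda k_1+f_1),\quad\mathsf Lk_2=h(-\lambda k_2+f_2),\quad\mathsf Lk_3=h^2(k_4+f_3),\quad\mathsf Lk_4=h^2f_4 .
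\]
Here $\lambda=\lambda(\alpha,\nu)$, $f_1,f_2=O(h+|k|^2)$ and $f_3,f_4=O(h+|k_1|+|k_2|)$. We work with bounded holomorphic $k$ that respect the reversor. For them $f_4$ is odd and has zero mean over $\TT^2$.

Let $\mathsf K$ multiply $e^{i(j\alpha+l\theta)}$ by $-i/(h^2\nu j+l)$ if $l\ne0$ and $|j|\le h^{-3/2}$, and by zero otherwise. The divisors have modulus at least $|l|/2$. Hence $\mathsf K$ is a convolution whose kernel has $L^2$ norm $O(h^{-3/4})$, and this bounds its operator norm.

We define a map $k\mapsto\tilde k$ as follows. The part of $\tilde k$ that oscillates in $\theta$ is $\mathsf K\mathsf R(k)$. The $\theta$-means are
\begin{gather*}
\av{\tilde k_1}=(h\nu\partial_\alpha-\lambda)^{-1}\av{f_1},\qquad\av{\tilde k_2}=(h\nu\partial_\alpha+\lambda)^{-1}\av{f_2},\\
\av{\tilde k_3}=(\nu\partial_\alpha)^{-1}\av{k_4+f_3},\qquad\av{\tilde k_4}=(\nu\partial_\alpha)^{-1}\av{f_4}-\bar f_3 .
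\end{gather*}
Here $\partial_\alpha^{-1}$ discards the mean and returns a function of zero mean, and $\bar f_3$ is the mean of $f_3$ over $\TT^2$. The first two inverses are integrals along horizontal lines. They are bounded uniformly in $h$, because $\Re(\lambda/\nu)$ stays away from zero.

Suppose that $|k_1|,|k_2|<M_1h$, $|k_4|<M_2h$ and $|k_3|<M_3h$. Then $\mathsf K\mathsf R(k)=O(h^{5/4})$, and the corresponding bounds for $\tilde k$ are $Ch$, $CM_1h$ and $CM_2h$, provided $1\ll M_1\ll M_2\ll M_3$ and $h$ is small. Lemma~\ref{lem:fix} gives a fixed point. It solves the invariance equation except for Fourier modes with $|j|>h^{-3/2}$. The defect is therefore negligible in a narrower strip.

\emph{Step 2: the correction.} The torus is a graph $(q,p,y)=(q_K,p_K,y_K)(x,\theta)$. Let $(\Delta_q,\Delta_p,\Delta_x,\Delta_y)(x,\theta)$ be the vector $\mathsf LK_\nu$ minus the vector field of $H$ on the torus. Put
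\[
R_\nu=\Delta_q\,(p-p_K)-\Delta_p\sin(q-q_K)+\Delta_x\,(y-y_K)+R^0(x,\theta).
\]
Choose $R^0$ so that $R^0(0,\theta)=0$ and $\partial_xR_\nu=-\Delta_y$ on the torus. Then the vector field of $R_\nu$ equals $\Delta$ on the torus.
\end{proof}

From here to the end of Section~\ref{sec:split}, $\nu$ is real and the dynamics is that of $H_\nu$. This Hamiltonian still has the form~\eqref{eq:Hav}.

\subsection{Local manifolds}

\begin{lemma}\label{lem:fibers}
There is $\varrho>0$ with the following property. For $|\xi|<2\varrho$ and $(\alpha,\theta)$ in a fixed strip, there is a unique point $Z^u_\nu(\xi,\alpha,\theta)$ whose first coordinate exceeds that of $K_\nu(\alpha,\theta)$ by $\xi$ and whose backward orbit stays within $C\varrho e^{\lambda_0ht}$ of the orbit of $K_\nu(\alpha,\theta)$. It is holomorphic in $(\xi,\alpha,\theta)$. If $Z^u_0$ is the same object for the frozen system, then
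\[
Z^u_\nu=Z_0^u+O(h),\qquad\partial_\theta Z^u_\nu=O(h^2)
\]
in the $C^4$ norm with respect to $(\xi,\alpha,\theta,\nu)$.
\end{lemma}

\begin{proof}
We use Perron's method in the time $\hat t=ht$. By~\eqref{eq:loc}, the deviation from the orbit on the torus satisfies a system with linear part $\operatorname{diag}(\lambda,-\lambda,0,0)$, where $\lambda=\lambda(\alpha+h\nu\hat t,\nu)$ and $\Re\lambda\ge2\lambda_0$. The remainder vanishes at zero and has Lipschitz constant $O(\varrho+h)$. Integrate the first equation from $0$ and the other three from $-\infty$. This gives a contraction in the norm $\sup_{\hat t\le0}e^{-\omega\hat t}|\cdot|$ for each $\omega\in[\lambda_0/2,\lambda_0]$.

Differentiation in $\nu$ and comparison with the frozen system bring in powers of $\hat t$, which we absorb by lowering $\omega$. This proves the first estimate. The family $Z^u_\nu$ is invariant by uniqueness. Its invariance equation expresses $\partial_\theta Z^u_\nu$ as $h$ times the defect of $Z_0^u$ in the frozen invariance equation, plus $O(h^2)$. That defect is zero, which proves the second estimate.
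\end{proof}

The curve $\xi\mapsto Z^u_\nu$ is the \emph{unstable fiber} of the point $K_\nu(\alpha,\theta)$. We define $Z^s_\nu(\eta,\alpha,\theta)$ by reversibility. The fibers form the manifolds $W^u_\nu$ and $W^s_\nu$. Their sections at fixed $\theta$ are Lagrangian, since in the past (for $W^s_\nu$, in the future) one tangent vector decays and the other stays bounded.

We follow these manifolds along the separatrix with $p>0$ for a time $O(1/h)$ and compare with the frozen system. For $x$ in a fixed disc around zero they are graphs
\begin{equation}\label{eq:graphs}
p=p^b_\nu(q,x,\theta)=hP_\nu(q,x)+O(h^2),\qquad y=y^b_\nu(q,x,\theta)=y_0(x,\nu)+O(h),\qquad b=u,s .
\end{equation}
Here $q$ lies in a fixed complex neighborhood of $[0,3\pi/2]$ for $b=u$ and of $[\pi/2,2\pi]$ for $b=s$. These estimates can be differentiated in $\nu$. The angle of the fiber through a point of $W^u_\nu$ is a holomorphic function $\alpha^u(q,x,\theta)=\hat\alpha(x,y_0)+O(h)$.

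\subsection{Continuation to the singularities}

We label the values of $q$ by $q=q^0(hu)$, using the separatrix~\eqref{eq:sep} for all $x$. Put
\[
d=d(u)=a/h-|\Im u|,\qquad\mathcal U=\{u:\ d(u)\ge\kappa,\ |\Re u|\le d(u)/8\}.
\]

\begin{lemma}\label{lem:cont}
For large $\kappa$ and small $c_0$ the graphs~\eqref{eq:graphs} extend holomorphically to $u\in\mathcal U$, $|x|<c_0$, $\theta\in\TT_\sigma$, and
\begin{equation}\label{eq:cont}
p^b=hP_\nu(q,x)+O(d^{-2}),\qquad y^b=y_0(x,\nu)+O(d^{-1}).
\end{equation}
There is $R>0$ such that the orbit of such a point of $W^u_\nu$ satisfies, for $-R/h\le t\le0$ and $d_t=d+|t|$,
\[
|u(t)-u-t|\le d_t/100,\qquad|x(t)-x|\le C/d,
\]
and also~\eqref{eq:cont} with $d_t$ in place of $d$. The same holds for $W^s_\nu$ in forward time.
\end{lemma}

\begin{proof}
Choose $R$ large and then $c<1/100$ small. Consider the discs of radius $cd_t$ around the points $u+t$, $-R/h\le t\le0$. Their distance from $\pm ia/h$ is comparable to $d_t$. By~\eqref{eq:sep}, on these discs
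\[
\mathsf s\asymp h|\psi_0|\asymp1/d_t .
\]
For $t=-R/h$ the disc corresponds to small values of $q$, where~\eqref{eq:graphs} applies.

We use the variables $u$, $x$, $\mathsf y=y-y_0(x,\nu)$ and $\mathsf e=\frac12p^2+h^2(\bar V-U)$. Then $p^2=h^2\psi_0^2\bigl(1+O(|x|+|\mathsf y|+d_t^2|\mathsf e|)\bigr)$, and we take the root close to $h\psi_0$. From~\eqref{eq:Hav} we get
\[
\dot u=1+O\bigl(|x|+|\mathsf y|+d_t^2|\mathsf e|+d_t^{-1}\bigr),\qquad\dot x,\ \dot{\mathsf y}=O(d_t^{-2}),\qquad\dot{\mathsf e}=O(d_t^{-4}).
\]
In the last equation the two terms $\pm h^2p\bar V_q$ cancel.

We prescribe $u$ and $x$ at $t=0$ and integrate their equations from there. We integrate the equations for $\mathsf y$ and $\mathsf e$ from $t=-R/h$, where we require the point to lie on the graph~\eqref{eq:graphs}. Their initial values are then $O(h)$ and $O(h^3)$. This defines a holomorphic map on the ball of paths with
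\[
|u(t)-u-t|<cd_t,\qquad|x(t)|<c_1,\qquad|\mathsf y(t)|<c_1,\qquad|\mathsf e(t)|<c_1d_t^{-2}.
\]
The image of a path satisfies
\[
|u(t)-u-t|\le C(c_1+\kappa^{-1})|t|,\quad|x(t)-x|\le C/d,\quad|\mathsf y(t)|\le C/d_t,\quad|\mathsf e(t)|\le C/d_t^3 .
\]
Take $c_1\ll c$, then $c_0=c_1/8$, and finally $\kappa$ large. Lemma~\ref{lem:fix} gives a solution. It is holomorphic in $(u,x,\theta)$, since the weights can be frozen locally in $u$. Its endpoint continues the graph, and the displayed bounds give the assertions for $W^u_\nu$. Reversibility gives those for $W^s_\nu$.
\end{proof}

\section{Generating functions and straightening}\label{sec:straight}

\subsection{The transport equation}

The form $p\,dq+y\,dx-H_\nu\,d\theta$ is closed on $W^b_\nu$. Let $S^b(q,x,\theta)$ be its primitives, normalized to agree on the torus. Their difference is
\begin{equation}\label{eq:D}
D=S^u-S^s=\int_{q_K}^qp^u\,dq'+\int_q^{q_K+2\pi}p^s\,dq' .
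\end{equation}
It is periodic in $\theta$, and $D(2\pi-q,-x,-\theta)=D(q,x,\theta)$. We also regard it as a function of $(u,x,\theta)$.

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item On the domain of Lemma~\ref{lem:cont} we have $D=h\cA_\nu(x)+O(d^{-2})$ and
\begin{equation}\label{eq:transport}
D_\theta+(1+A)D_u+BD_x=0 .
\end{equation}
The coefficients are holomorphic, real for real arguments, and satisfy
\[
A=O(|x|+d^{-1}),\qquad B=B_0(u)+O\bigl(d^{-2}(|x|+d^{-1})\bigr),\qquad B_0=O(d^{-2}).
\]
\item For $q=\pi$ and $x=O(h^2)$,
\[
D_x=h\cA_\nu''(0)\,x+O(h^4),\quad D_{xx}=h\cA_\nu''(0)+O(h^2),\quad D_{x\theta}=O(h^4),\quad\alpha^u_\theta=O(h^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. By~\eqref{eq:graphs} and~\eqref{eq:D}, $D=h\cA_\nu+O(h^2)$ at $u=0$. By~\eqref{eq:cont}, $D_u=h\psi_0(p^u-p^s)=O(d^{-3})$. This gives the estimate of $D$. Subtracting the Hamilton--Jacobi equations for $S^u$ and $S^s$, we obtain $D_\theta+\mathsf aD_q+BD_x=0$. Here $\mathsf a$ and $B$ are the means of $\partial_pH_\nu$ and $\partial_yH_\nu$ over the segment from $(p^s,y^s)$ to $(p^u,y^u)$. Thus
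\begin{equation}\label{eq:ab}
\mathsf a=hP_\nu(q,x)+O(d^{-2}),\qquad B=h^2\bar V_y(q,x,y_0)+O(d^{-3}).
\end{equation}
It remains to put $1+A=\mathsf a/(h\psi_0)$ and to use $P_\nu=\psi_0(1+O(x))$.

2. Let $F=F_0(x)+O(h)$ be holomorphic and $\theta$-periodic on a fixed neighborhood of $q=\pi$, $x=0$. Suppose that $F_\theta+\mathsf aF_q+BF_x$ is a constant of order $h^2$, with coefficients of the form~\eqref{eq:ab}. Since $F_q=O(h)$, we get $F_\theta=O(h^2)$. Differentiating the equation gives
\[
F_{\theta\theta}=-\mathsf a_\theta F_q-B_\theta F_x-\mathsf aF_{q\theta}-BF_{x\theta}=O(h^3),
\]
so $F_\theta=O(h^3)$ by periodicity. This applies to $F=\alpha^u$ and to $F=D/h$. The other claims follow from Cauchy's inequality and from $D_x(\pi,0,0)=0$.
\end{proof}

\subsection{Straightening}

We work on $u=ir$, where $\partial_u=-i\partial_r$, in two cases. In the first, $|r|\le r_*=a/h-\kappa_0$ and $d=a/h-|r|$. In the second, $r\le-\kappa_0$ and $d=-r$. The constant $\kappa_0\ge2\kappa$ is large. Following~\cite{Gul}, we use the norms and the operator
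\[
\|F\|_j=\sum_ke^{\sigma|k|/2}\sup_rd^j|F^{[k]}(r)|,\qquad
(\cG F)^{[k]}(r)=i\int_{r_k}^re^{k(r-r')}F^{[k]}(r')\,dr' .
\]
Here $r_k$ is the right end of the interval for $k>0$ and the left end for $k<0$. We take $r_0=0$ in the first case and $r_0=-\kappa_0$ in the second. Then $(\partial_u+\partial_\theta)\cG F=F$, $\|F_1F_2\|_{i+j}\le\|F_1\|_i\|F_2\|_j$ and $\|F\|_j\le\|F\|_{j+1}/\kappa_0$. Since $d(r)/d(r')\le1+|r-r'|$, we have
\begin{equation}\label{eq:G}
\|\partial_u\cG F\|_j+\|\partial_\theta\cG F\|_j\le C\|F\|_j,\qquad j=1,2,3,
\end{equation}
with an absolute constant. In the first case, integration of the zero mode also gives $\|\cG F\|_1\le C\|F\|_2$.

\begin{lemma}\label{lem:straight}
Let $\|A\|_1\le C_A$, and let $\kappa_0$ be large in terms of $C_A$. There is a $C^1$ function $W(r,\theta)$, holomorphic in $A$, with $\av W(r_0)=0$ and $|\nabla W|\le C/d$, such that
\[
z=\exp(r+i\theta-iW)
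\]
embeds the cylinder in the plane, and every $C^1$ solution of $F_\theta+(1+A)F_u=0$ is a holomorphic function of $z$. If in the second case $\av A=O(d^{-2})$, then $W$ tends to a constant as $r\to-\infty$.
\end{lemma}

\begin{proof}
By~\eqref{eq:G}, the equation $Q=-A(1+\partial_u\cG Q)$ is a contraction in the norm $\|\cdot\|_1$. Put $W=\cG Q$. Then $z_\theta+(1+A)z_u=0$. The map $z$ is an embedding because $|\nabla W|\le\frac12$. A solution $F$ is annihilated by the same nonzero complex vector field as $z$. Hence $dF\wedge dz=0$, which is the Cauchy--Riemann equation. Under the last assumption $\av Q=O(d^{-2})$ is integrable.
\end{proof}

\begin{lemma}\label{lem:cyl}
In the first case, for $|\beta|<h$ there is a solution $X_\beta(r,\theta)=O(1/d)$ of
\[
X_\theta+\bigl(1+A(u,X,\theta)\bigr)X_u=B(u,X,\theta),
\]
holomorphic in $\beta$, with $\|A(u,X_\beta,\theta)\|_1\le C$. At $r=0$ we have $X_\beta=\beta+O(h^3)$ and $\partial_\theta X_\beta=O(h^3)$.
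\end{lemma}

\begin{proof}
We put $X=\beta+\cG Q$ and solve $Q=B(u,X,\theta)-A(u,X,\theta)\partial_u\cG Q$. Note that $\|X\|_1\le a+C\|Q\|_2$. If $\|X\|_0$ is small, expansion in powers of $X$ gives $\|B\|_2\le C_B$ and $\|A\|_1\le C(1+\|X\|_1)$. For large $\kappa_0$ the ball $\|Q\|_2<8C_B$ is therefore mapped into the ball of radius $2C_B$, and Lemma~\ref{lem:fix} applies. Lemma~\ref{lem:D} gives $\|Q-B_0\|_3\le C$. The estimates at $r=0$ follow from~\eqref{eq:G}, since $B_0$ does not depend on $\theta$.
\end{proof}

By~\eqref{eq:transport}, the function $F_\beta(r,\theta)=D(ir,X_\beta,\theta)$ satisfies the equation of Lemma~\ref{lem:straight} with $A=A(u,X_\beta,\theta)$. It is bounded, and $|W|\le C\log(1/h)$. Therefore
\begin{equation}\label{eq:Laurent}
F_\beta=\sum_kc_k(\beta)z^k\qquad\text{for }\ \bigl|\log|z|\bigr|<a/h-C\log(1/h).
\end{equation}
For real $\beta$ both fixed point problems commute with the involution $F(r,\theta)\mapsto\overline{F(-r,\theta)}$. Hence $X_\beta$, $W$ and $F_\beta$ are real at $r=0$. The quantity that drives the drift is
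\begin{equation}\label{eq:Theta}
\Theta(\beta,\theta)=\partial_\theta F_\beta(0,\theta)=D_\theta+D_x\,\partial_\theta X_\beta,
\end{equation}
where the right-hand side is evaluated at $q=\pi$, $x=X_\beta(0,\theta)$. By~\eqref{eq:Laurent}, $\Theta=O(e^{-a/(2h)})$ for $|\beta|<h$ and $\theta$ in a fixed strip.

\section{The inner equation and the Stokes constant}\label{sec:inner}

\subsection{The two invariant surfaces}

The next two lemmas are known in other forms~\cite{Gel97,Bal06}. We include proofs because we need holomorphic dependence on a complex profile. Let $\cS^u$ and $\cS^s$ be the half-planes $\Im u\pm\frac12\Re u<-\kappa$, with the upper sign for $\cS^u$. All constants are locally uniform in $g$.

\begin{lemma}\label{lem:innerman}
For large $\kappa$ there are functions $\zeta^b(u,\theta)=u+O(1/u)$ on $\cS^b\times\TT_\sigma$, holomorphic in $(u,\theta,g)$, such that $\zeta^b(u+t,\theta+t)$ solves~\eqref{eq:inner}. These solutions fill invariant surfaces
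\[
\dot\zeta=1+E^b(\zeta,\theta),\qquad E^b=O(1/\zeta),\qquad\av{E^b}=O(1/\zeta^2).
\]
Suppose that a solution stays in a closed subsector of $\cS^u$ for $t\le0$, with $|\zeta(t)|\asymp|\zeta(0)|+|t|$ large and $\dot\zeta=1+O(1/\zeta)$. Then it lies on the surface with $b=u$. The same holds for $b=s$ and $t\ge0$.
\end{lemma}

\begin{proof}
Let $g_1$ and $g_2$ be the first and second primitives of $g-1$ with zero mean. Substitute
\[
\zeta=u-g_2/u+\mathsf x,\qquad\dot\zeta=1-g_1/\zeta-3g_2/\zeta^2+\mathsf r,\qquad\dot u=1 .
\]
For $|\mathsf x|<1$ and $|\mathsf r|<|u|^{-3/2}$, equation~\eqref{eq:inner} becomes
\[
\dot{\mathsf x}=\mathsf r+O(u^{-2}),\qquad\dot{\mathsf r}=2\mathsf r/u+O(u^{-3}).
\]
Integrate the equations for $\mathsf x$ and $\mathsf r/u^2$ along $(u+t,\theta+t)$, from $t=-\infty$ for $b=u$ and from $t=+\infty$ for $b=s$. The result satisfies $|\mathsf x|\le C|u|^{-1/2}$ and $|\mathsf r|\le C|u|^{-2}$, so Lemma~\ref{lem:fix} applies. At the fixed point $\mathsf x=O(1/u)$. Inverting $u\mapsto\zeta^b$ gives $E^b=-g_1/\zeta+O(\zeta^{-2})$.

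For the last assertion let $\delta=\dot\zeta-1-E^u(\zeta,\theta)=O(1/\zeta)$. Invariance of the surface gives
\[
\dot\delta=\bigl(2\dot\zeta/\zeta-\delta/\zeta-E^u_\zeta\bigr)\delta=\bigl(2\dot\zeta/\zeta+O(\zeta^{-2})\bigr)\delta .
\]
If $\delta\not\equiv0$, then $\delta/\zeta^2$ has a nonzero limit as $t\to-\infty$, which is impossible.
\end{proof}

Put
\[
\cD(\zeta,\theta)=-\int_{-i\infty}^\zeta(E^u-E^s)(\zeta',\theta)\,\frac{d\zeta'}{\zeta'^2}.
\]

\begin{lemma}\label{lem:chi}
The limit $\chi[g]=\lim_{d\to+\infty}e^{d-i\theta}\cD(-id,\theta)$ exists, does not depend on $\theta$ and is holomorphic in $g$. Moreover, $\chi[g(\cdot+c)]=e^{ic}\chi[g]$ for $c$ in the strip of analyticity of $g$. In the sector $|\Re\zeta|\le-\Im\zeta$, for large $|\zeta|$:
\begin{enumerate}
\item $\cD=O(e^{\Im\zeta})$;
\item if $\chi[g]\ne0$, then $|\cD|\asymp e^{\Im\zeta}$;
\item if $\chi[g]=0$, then $\cD=O(e^{2\Im\zeta})$.
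\end{enumerate}
\end{lemma}

\begin{proof}
The invariance of the surfaces means that
\[
\partial_\theta\frac{1+E^b}{\zeta^2}+\partial_\zeta\frac{(1+E^b)^2}{2\zeta^2}=-\frac g{\zeta^3}.
\]
Subtracting and integrating, we get $\cD_\theta+(1+A)\cD_\zeta=0$ with $A=\frac12(E^u+E^s)$. By the second case of Lemma~\ref{lem:straight}, on the imaginary axis $\cD$ is a holomorphic function of $z$ in a punctured disc. It tends to zero at $z=0$, and $ze^{d-i\theta}$ has a nonzero limit. This proves the existence and holomorphy of $\chi$, and items 1--3 on the axis for real $\theta$.

The function $\cD$ is constant along $\dot\zeta=1+A$, $\dot\theta=1$. From any point of the sector we can follow this flow for a bounded imaginary time to make $\theta$ real, and then for a real time to reach the axis. On the way $\Im\zeta$ changes by $O(1)$, so the estimates extend to the sector. The shift formula is clear for real $c$ and extends by holomorphy.
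\end{proof}

Up to a constant factor, $\chi[g]$ is the Stokes constant attached in~\cite{Gul} to the forcing $g-1$.

\subsection{Proof of Theorem~\ref{thm:stokes}}

Suppose that $\chi[g]=0$. We use the variable $v=iu$. In this proof $\|\cdot\|$ is the sum of the moduli of the Fourier coefficients in $\theta$.

\paragraph{Step 1: the two parametrizations are close.} Let $\delta=\zeta^u-\zeta^s$, and let $v$ run along a horizontal half-line with $|\Im v|\le2$. From $(\partial_u+\partial_\theta)\zeta^b=1+E^b(\zeta^b,\theta)$ and item~3 of Lemma~\ref{lem:chi} we get
\[
(\partial_v+n)\delta^{[n]}=(Q_1\delta+Q_2)^{[n]},\qquad\|Q_1\|=O(|v|^{-2}),\qquad\|Q_2\|=O(e^{-3\Re v/2}).
\]
We know that $\delta\to0$. Integrate the modes $n\ge1$ from a distant point of the half-line and the modes $n\le0$ from infinity. Since $\|Q_1\|$ has a small integral, the resulting equation is a contraction both in $\sup\|\delta\|$ and in $\sup e^{\Re v}\|\delta\|$. Its bounded solution is unique, so $\|\delta\|=O(e^{-\Re v})$.

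The functions $k^b=2\log(u/\zeta^b)=O(v^{-2})$ satisfy, by~\eqref{eq:inner},
\begin{equation}\label{eq:k}
(\partial_v-i\partial_\theta)^2k=2v^{-2}(ge^k-1).
\end{equation}
Their difference $\Delta=k^u-k^s$ is $O(e^{-\Re v})$ for $|\Im v|\le2$. For large $\Re v$, the function $k^u$ is defined when $\Im v\le2$ and $k^s$ when $\Im v\ge-2$.

\paragraph{Step 2: a convolution equation.} Fix a large real $v_1$, and for $0\le s<1$ put
\[
2\pi i\,\hat k(s)=\int_{v_1-i\infty}^{v_1}e^{sv}k^u\,dv+\int_{v_1}^{v_1+i\infty}e^{sv}k^s\,dv+\int_{v_1}^{+\infty}e^{sv}\Delta\,dv .
\]
By Step~1,
\begin{equation}\label{eq:upper}
\|\hat k(s)\|\le C/(1-s).
\end{equation}
For $0<b<1$ consider the Cauchy integral
\[
\mathsf c(v)=\frac{e^{-bv}}{2\pi i\,v^2}\int_{v_1-2}^{+\infty}\frac{e^{bt}t^2\Delta(t)}{t-v}\,dt .
\]
It jumps by $\Delta$ across the real axis. Deforming the contour shows that for $\Re v\ge v_1-1$ each of its two branches extends a unit distance beyond the axis and is $O(e^{-b\Re v}|v|^{-2})$. Let $k=k^s+\mathsf c$ above the axis and $k=k^u+\mathsf c$ below it. This function is holomorphic in the half-plane $\Re v\ge v_1$ and is $O(v^{-2})$. Each Fourier mode of~\eqref{eq:k} holds for $k$ with an error $O(e^{-b\Re v}|v|^{-2})$.

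Take the inverse Laplace transform along a vertical line. The transform of the error vanishes for $s<b$. The transform of $k$ equals $\hat k(s)$ for $s<b$, as one sees by folding the two halves of the line onto the real axis in the term with $\mathsf c$. Moving the line to $\Re v=1/s$ shows that $\|\hat k(s)\|=O(s)$ as $s\to0$. Since $b$ is arbitrary, on $[0,1)$ we obtain
\begin{equation}\label{eq:conv}
(n-s)^2\,\hat k^{[n]}=2\Bigl[s\,(g-1)+s*\Bigl(g\sum_{j\ge1}\frac{\hat k^{*j}}{j!}\Bigr)\Bigr]^{[n]},
\end{equation}
where $(F_1*F_2)(s)=\int_0^sF_1(t)F_2(s-t)\,dt$.

\paragraph{Step 3: positivity.} Work on $[0,b]$ with $b<1$. Let $\hat k_+$ have the Fourier coefficients $\max\{\Re\hat k^{[n]},0\}$, and put
\[
N=\hat k-\hat k_+,\qquad\mathsf m(s)=\sup_{0<t\le s}\|N(t)\|/t<\infty .
\]
The number $|N^{[n]}|$ is the distance from $\hat k^{[n]}$ to $[0,\infty)$. If $\hat k$ is replaced by $\hat k_+$, the right-hand side of~\eqref{eq:conv} becomes nonnegative. Hence $(n-s)^2|N^{[n]}|$ is at most the change of the right-hand side under this replacement. In the sum over $j$, the term $j=1$ changes by $N$, and the rest changes by $O(\int_0^t\|N\|)$ at the point $t$. This gives
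\[
\sum_{n\ne0}|N^{[n]}(s)|\le Cs\int_0^s\mathsf m .
\]
Using this bound and $g^{[0]}=1$ in the equation with $n=0$, we get
\[
|N^{[0]}(s)|\le\frac2{s^2}\int_0^s(s-t)\Bigl(t\,\mathsf m(s)+Ct\int_0^s\mathsf m\Bigr)dt=\frac s3\Bigl(\mathsf m(s)+C\int_0^s\mathsf m\Bigr).
\]
Thus $\mathsf m(s)\le\frac13\mathsf m(s)+C\int_0^s\mathsf m$, and $\mathsf m\equiv0$ by Gronwall's inequality. So all $\hat k^{[n]}$ are nonnegative on $[0,1)$. Now~\eqref{eq:conv} with $n=1$ gives
\[
\hat k^{[1]}(s)\ge\frac{2g^{[1]}s}{(1-s)^2}.
\]
This contradicts~\eqref{eq:upper} as $s\to1$. Theorem~\ref{thm:stokes} is proved.

\section{Lower bound for the splitting}\label{sec:split}

\begin{proposition}\label{prop:split}
There are numbers $\gamma$ and $\theta_*$, depending on $\nu$ and $h$, such that
\[
h^Ce^{-a/h}\le\gamma\le h^{-C}e^{-a/h},\qquad\Theta(\beta,\theta)=\gamma\bigl(\sin(\theta-\theta_*)+O(h\log(1/h))\bigr)
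\]
for real $\theta$ and real $\beta=O(h^2)$.
\end{proposition}

\begin{proof}
First take $\beta=0$, and put $\ell=r_*+\Im\av W(r_*)-1=a/h+O(\log(1/h))$. The image of $z$ contains the annulus $e^{-\ell}<|z|<e^\ell$. We claim that
\begin{equation}\label{eq:claim}
|c_1(0)|\,e^\ell\ge c>0
\end{equation}
for all small $h$. Suppose instead that this product tends to zero along a sequence of pairs $(h,\nu)$ with $h\to0$.

\emph{Step 1: passage to the limit.} Put $\zeta=u-ia/h$ and $w=he^{-iq}$. We may assume that $\nu$ converges. Then $w$ tends to a constant multiple of $1/\zeta$. In the variables $(w,p,x,y)$ the Hamiltonian~\eqref{eq:H} tends to $\frac12p^2+w^2V^{[-2]}$, and the averaging change and $H_\nu$ converge as well. In the limit we write $q$ for $i\log w$.

By Montel's theorem we may assume that $p^b$, $y^b$ and $D$ converge on the sector $\Im\zeta<-\kappa$, $|\Re\zeta|<|\Im\zeta|/8$. The bounds and the equations for $X_0$ and $W$ show that their first derivatives are locally equicontinuous. So we may also assume that $X_0$ and $ze^{-\ell}$ converge in $C^1_{\rm loc}$ on the half-cylinder $\zeta=-id$, $d\ge\kappa_0$.

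We keep the same letters for the limits and write $z$ for the limit of $ze^{-\ell}$. The estimates of Lemma~\ref{lem:cont} now hold for entire half-orbits, and $\log|z|=-d+O(\log d)$. On the cylinder $x=X_0$, the function $D=O(d^{-2})$ is holomorphic in $z$ for $0<|z|<1$. By our assumption its first Laurent coefficient is zero. Hence
\begin{equation}\label{eq:toosmall}
D=O(|z|^2)\quad\text{on the cylinder}.
\end{equation}

\emph{Step 2: reduction to the inner equation.} Undo the averaging change, and then make the canonical change $\tilde q=q+\Phi_p$, $\tilde x=x+\Phi_y$, $\tilde p=p$, $\tilde y=y$. By (H5) the limit Hamiltonian becomes
\[
\tfrac12\tilde p^2+e^{-2i\tilde q}\,\Gamma(\tilde x,\theta).
\]
So $\tilde x$ is a first integral. The function $\tilde\zeta=\pm(2\av\Gamma)^{-1/2}e^{i\tilde q}$ has derivative $i\tilde p\tilde\zeta$ and satisfies~\eqref{eq:inner} with $g=\Gamma(\tilde x,\cdot)/\av\Gamma$.

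On the limit manifolds $(\tilde q,\tilde x)=(q,x)+(\Phi_p,\Phi_y)(0,y_0(x,\nu))+O(1/d)$. Since $y_0$ is even in $x$, they are graphs over $(\tilde q,\tilde x)$ for small $x$ and large $d$. The limit of~\eqref{eq:cont} gives
\[
\tilde p^2=-\tilde\zeta^{-2}\bigl(1+O(1/d)\bigr),\qquad\tilde p=-i\zeta^{-1}\bigl(1+O(|x|+1/d)\bigr).
\]
With the right sign we thus have $\tilde\zeta=\zeta(1+O(|x|+1/d))$ and $d\tilde\zeta/dt=1+O(1/\tilde\zeta)$, along the entire half-orbits. By Lemmas~\ref{lem:cont} and~\ref{lem:innerman}, the limit manifold $W^b$ satisfies
\begin{equation}\label{eq:ident}
i\tilde p\tilde\zeta=1+E^b(\tilde\zeta,\theta;\tilde x).
\end{equation}

\emph{Step 3: change of generating functions.} At fixed $\theta$ write $\tilde p\,d\tilde q+\tilde y\,d\tilde x=p\,dq+y\,dx+dS_1$, where the variables without a tilde are the averaged ones. The restrictions $\tilde S^b=S^b+S_1|_{W^b}$ generate the two graphs over $(\tilde q,\tilde x)$. Let $\tilde D=\tilde S^u-\tilde S^s$.

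Take a point $Z\in W^u$ at distance $\delta$ from $W^s$, measured in the coordinates $(q,p,x,y)$. Let $Z_1\in W^s$ have the same $(q,x)$ as $Z$, and let $Z_2\in W^s$ have the same $(\tilde q,\tilde x)$. The graphs and the change of variables have bounded derivatives, so both points are within $O(\delta)$ of $Z$. Join $Z$ to $Z_1$ and $Z_2$ within the fibers of the two projections, and join $Z_1$ to $Z_2$ within $W^s$. The difference $\tilde D-D$ at $Z$ is the integral of $p\,dq+y\,dx$ around this triangle. Therefore
\begin{equation}\label{eq:triangle}
\tilde D-D=O(\delta^2).
\end{equation}
In particular $\tilde D\to0$ as $d\to\infty$. By~\eqref{eq:ident}, $\partial_{\tilde\zeta}\tilde D=-(E^u-E^s)/\tilde\zeta^2$, and so $\tilde D=\cD(\tilde\zeta,\theta;\tilde x)$.

Over the cylinder, $x=O(1/d)$, whence $\tilde\zeta=-id+O(1)$ and $\tilde x=\tilde x_\nu+O(1/d)$. By item~1 of Lemma~\ref{lem:chi} and Cauchy's inequality, the first derivatives of $\tilde D$ are $O(e^{-0.9d})$ there. Hence $\delta=O(e^{-0.9d})$.

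\emph{Step 4: $\tilde x$ is almost constant on the cylinder.} Regard $\tilde x$, taken on $W^u$, as a function of $(q,x,\theta)$. It is constant along the characteristic field of $W^u$, which differs from the field in~\eqref{eq:transport} by $O(\delta)$. On functions restricted to the cylinder, the latter field acts as
\[
\partial_\theta+(1+A)\partial_u=\bigl(-2i+O(1/d)\bigr)\,\bar z\,\partial_{\bar z}.
\]
Hence $\partial_{\bar z}\tilde x=O(|z|^{-0.2})$. The Cauchy transform of such a function differs from its value at the origin by $O(|z|^{0.8})$. Subtracting it from $\tilde x$ leaves a bounded holomorphic function. Thus $\tilde x=\tilde x_\nu+O(|z|^{0.8})$.

Together with~\eqref{eq:toosmall} and~\eqref{eq:triangle}, this gives
\[
\cD(\tilde\zeta,\theta;\tilde x_\nu)=O\bigl(|z|^2+e^{-1.8d}+e^{-0.9d}|z|^{0.8}\bigr)=O(e^{-1.5d}).
\]
This contradicts (H5) and item~2 of Lemma~\ref{lem:chi}, so~\eqref{eq:claim} holds.

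\emph{Step 5: dependence on $\beta$.} Compute $c_1(\beta)$ by integrating over the circle $r=r_*$. We find $c_1(\beta)=\exp(-r_*+i\av W(r_*))\,\mathsf j(\beta)$, where $\mathsf j$ is bounded and holomorphic for $|\beta|<h$, and $|\mathsf j(0)|\ge c$. The function $\av W(r_*)$ is holomorphic in $\beta$ and is $O(\log(1/h))$. By Cauchy's inequality, $c_1(\beta)=c_1(0)(1+O(h\log(1/h)))$ for $\beta=O(h^2)$. At $r=0$ we have $W,W_\theta=O(h)$, and $c_{-1}=\bar c_1$ for real $\beta$. The terms of~\eqref{eq:Laurent} with $|k|\ge2$ contribute $O(h^{-C}e^{-2a/h})$. The proposition follows with $\gamma=2|c_1(0)|$.
\end{proof}

\section{Construction of the drifting orbits}\label{sec:drift}

In this section all variables are real and the flow is that of the true Hamiltonian $H$.

\subsection{Passage near the tori}

We introduce new coordinates $(\xi,\eta,\alpha,\nu)$ by the map
\[
(\xi,\eta,\alpha,\nu)\mapsto Z^u_\nu(\xi,\alpha,\theta)+Z^s_\nu(\eta,\alpha,\theta)-K_\nu(\alpha,\theta),
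\]
where the sum is taken in the coordinates of~\eqref{eq:loc}. By Lemma~\ref{lem:fibers}, for small $\varrho$ this is a diffeomorphism of the \emph{box} $|\xi|,|\eta|\le\varrho$. The transformed vector field, divided by $h$, is $O(h)$-close in $C^3$ to the transformed frozen field.

On $\{\eta=0\}$ the field differs negligibly from that of $H_\nu$, for which $\dot\eta=\dot\nu=0$ and $\dot\alpha=h^2\nu$. The analogous statement holds on $\{\xi=0\}$. Taylor's formula gives
\begin{equation}\label{eq:box}
\begin{aligned}
\dot\xi&=h\lambda_1\xi+n_1,&\dot\alpha&=h^2\nu+h\xi\eta\,\lambda_3+n_3,\\
\dot\eta&=-h\lambda_2\eta+n_2,&\dot\nu&=h\xi\eta\,\lambda_4+n_4 .
\end{aligned}
\end{equation}
Here the functions $\lambda_i$ are bounded in $C^1$, $\lambda_1,\lambda_2\ge2\lambda_0$, and the $n_i$ are negligible in $C^1$.

We use two kinds of $C^1$ curves in the box at a given time. Both are graphs over $\xi$.
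\begin{itemize}
\item An \emph{unstable arc} with base $(\alpha,\nu)$ is a graph over $|\xi|\le\varrho$ that lies within $\delta_h=\exp(-h^{-5/4})$ of the constant $(0,\alpha,\nu)$ in $C^1$.
\item A \emph{crossing arc} with base $(\alpha,\nu)$ is a graph over $|\xi|\le h^{2K}$ with slope at most $h^{-K}$ that passes through a point $(0,\eta,\alpha,\nu)$ with $|\eta|\le\varrho/2$. The constant $K\ge1$ is fixed in Lemma~\ref{lem:turn}.
\end{itemize}

\begin{lemma}\label{lem:pass}
Let $h^{-3}\le T\le e^{2a_*/h}$. After the time $T$, the image of a crossing arc with base $(\alpha,\nu)$ contains an unstable arc with base $(\alpha+h^2\nu T,\nu)$. The orbits that form it stay in the box.
\end{lemma}

\begin{proof}
While an orbit is in the box, $\nu$ changes by $O(\varrho)$, and the orbit can leave only through the faces $\xi=\pm\varrho$, which it crosses transversally. The two ends of the arc leave through opposite faces before the time $T$. Hence some subarc stays in the box up to the time $T$, and its image joins these faces.

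Let $n$ denote negligible quantities. By~\eqref{eq:box}, the orbits of the subarc satisfy
\[
|\xi(t)|\le\varrho e^{-h\lambda_0(T-t)}+n,\qquad|\eta(t)|\le\varrho e^{-h\lambda_0t}+n .
\]
So $\xi$ is negligible on $[0,T/2]$, and $\eta$ is negligible on $[T/2,T]$. In particular the subarc has negligible length. The final values of $\eta$, $\alpha$, $\nu$ therefore differ negligibly from $0$, $\alpha+h^2\nu T$, $\nu$.

Let $\varsigma$ be the slope of the tangent vector, that is, the length of its $(\eta,\alpha,\nu)$-part divided by that of its $\xi$-part. For small $\varrho$ the variational equations of~\eqref{eq:box} give
\[
\dot\varsigma\le-h\lambda_0\varsigma+C(h|\eta|+n)+C(h|\xi|+n)\varsigma^2 .
\]
Initially $\varsigma\le h^{-K}$. On $[0,T/2]$ the quadratic term is negligible, so $\varsigma(T/2)\le C\varrho\le1$. On $[T/2,T]$ the quadratic term is at most $h\lambda_0\varsigma/2$, and the middle term is negligible. Thus $\varsigma(T)$ is negligible.
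\end{proof}

\subsection{One turn of the pendulum}

Fix a large $R$, and put $\alpha_\nu=\alpha^u(\pi,0,0)-h\nu R$.

\begin{lemma}\label{lem:turn}
There are a constant $K$ and numbers $\Lambda_\nu$, $\theta_\nu$ with $h^Ce^{-a/h}\le\Lambda_\nu\le h^{-C}e^{-a/h}$ such that the following holds for every real $\theta_0$. An unstable arc with base $(\alpha_\nu,\nu)$ at the time $\theta_0-R/h$ has an image at the time $\theta_0+R/h$ that contains a crossing arc. The base of this crossing arc has the frequency
\[
\nu+\Lambda_\nu\bigl(\sin(\theta_0-\theta_\nu)+o(1)\bigr),
\]
where $o(1)\to0$ uniformly as $h\to0$.
\end{lemma}

\begin{proof}
On the section $q=\pi$ we use the coordinates $(x,\theta,y,H)$. For a point close to the stable manifolds, define $\nu'$ by the equation $y=y^s_{\nu'}(\pi,x,\theta)$. Let $\Xi$ be the value of $H$ at this point minus its value at the point of $W^s_{\nu'}$ with the same $(x,\theta)$. Then $\Xi=0$ is the equation of the trace of $\bigcup_{\nu'}W^s_{\nu'}$ on the section.

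\emph{Step 1: the exact fiber.} Follow the unstable fiber with base $(\alpha_\nu,\nu)$ under the flow of $H_\nu$. Its orbits meet the section along the curve
\[
\alpha^u(\pi,x,\theta)=\alpha^u(\pi,0,0)+h^2\nu(\theta-\theta_0).
\]
We keep the part $|\theta-\theta_0|\le1$. For large $R$ it comes from points with $0<\xi<\varrho/2$. We have $\alpha^u_x=\nu/U_y+O(h)$, where $U_y$ is evaluated at $(0,y_0(0,\nu))$. By Lemma~\ref{lem:D} this curve is
\[
x=h^2U_y\,(\theta-\theta_0)+O(h^3).
\]
Here and in the next two displays the remainders are estimated in $C^1$ along the curve.

Since $y^u_\nu-y^s_\nu=D_x$, Lemma~\ref{lem:D} and~\eqref{eq:graphs} give
\[
\nu'-\nu=\frac{D_x}{\partial_\nu y_0+O(h)}=h^3\,\frac{\cA_\nu''(0)U_y}{\partial_\nu y_0}\,(\theta-\theta_0)+O(h^4).
\]
The values of $H$ on $W^u_\nu$ and $W^s_\nu$ differ by $-D_\theta$, up to a negligible error. The value on $W^s_\nu$ is $h^2\cE(\nu)+O(h^3)$, and this estimate can be differentiated in $\nu$. By Lemma~\ref{lem:cyl}, $x=X_\beta(0,\theta)$ for a real $\beta=O(h^2)$, and~\eqref{eq:Theta} gives $D_\theta=\Theta+O(h^3)D_x$. Hence, up to a negligible error,
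\begin{equation}\label{eq:Xi}
\Xi=-\Theta(\beta,\theta)-h^2\bigl(\cE'(\nu)+O(h)\bigr)(\nu'-\nu)=-h^5\cA_\nu''(0)U_y^2\,(\theta-\theta_0)+O(h^6).
\end{equation}

\emph{Step 2: the true arc.} The maps induced by the flow from the initial time slice to the section, and from the section to the final time slice, involve times $O(1/h)$. Their first two derivatives, and those of their inverses, are bounded by powers of $1/h$. Passing from $H_\nu$ or $H_{\nu'}$ to $H$ changes them negligibly. So the true arc traces a curve on the section on which~\eqref{eq:Xi} holds with an additional error $O(h^{-C}\delta_h)$ in $C^1$.

By (H3), $\Xi$ has a zero on this curve at $\theta=\theta_0+O(h)$, and $|d\Xi/d\theta|\ge ch^5$. At the zero, \eqref{eq:Xi} and Proposition~\ref{prop:split} give the asserted value of $\nu'$, with $\Lambda_\nu=\gamma/(h^2|\cE'|)$ and $\theta_\nu$ equal to $\theta_*$ or $\theta_*+\pi$.

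At the final time the image of $\{\Xi=0\}$ is negligibly close in $C^1$ to a part of $\{\xi=0,\ |\eta|<\varrho/3\}$, and the coordinate $\nu$ on it differs negligibly from $\nu'$. Along the image of our curve, the derivative of $\xi$ with respect to length is therefore bounded below by a power of $h$, on a piece around the crossing whose length is a power of $h$. This piece contains a crossing arc if $K$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Let $\Lambda_0=h^Ce^{-a_*/h}$ be a lower bound for $\Lambda_\nu$ on $[\nu_1,\nu_2]$. Put $\Omega(\nu)=1/(h^2|\nu|)$. Let $\cR$ be the set of frequencies for which $\Omega$ is rational with denominator at most $100$. It has $O(h^{-2})$ points in our range, and the gaps between them are comparable to $h^2$. Write $\Delta(\nu)$ for the distance from $\nu$ to $\cR$.

Suppose we have a crossing arc with frequency $\nu\in[\nu_1,\nu_2]$ and $\Delta(\nu)\ge\Lambda_0/5$. The times $T\ge h^{-3}$ for which Lemma~\ref{lem:pass} yields the base $(\alpha_\nu,\nu)$ form an arithmetic progression with step $2\pi\Omega$. So do the corresponding values of $\theta_0$ in Lemma~\ref{lem:turn}.

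By Dirichlet's theorem there is $1\le k\le100$ such that the distance from $k\Omega$ to the integers is at most $1/100$. This distance is at least $c\Delta(\nu)/h^2$. Hence among the first $Ch^2/\Delta(\nu)$ terms of the progression we can find $\theta_0$ within $2\pi/100$ of any prescribed phase. The waiting time is at most $h^{-3}+C/\Delta(\nu)$, which is allowed in Lemma~\ref{lem:pass}.

If we aim at the phase $\theta_\nu+\pi/2$, the frequency increases by an amount in $[0.99\Lambda_\nu,1.01\Lambda_\nu]$. If we aim at $\theta_\nu+\pi/6$, it increases by an amount in $[0.44\Lambda_\nu,0.56\Lambda_\nu]$. The two outcomes differ by more than $0.4\Lambda_0$ and by much less than $h^2$. So at least one of them is at distance at least $\Lambda_0/5$ from $\cR$. We choose that one and repeat.

Start from a piece of the $\xi$-axis with a frequency $\nu^{(0)}=\nu_1+O(h^2)$ such that $\nu^{(0)}\ge\nu_1$ and $\Delta(\nu^{(0)})\ge\Lambda_0$. We obtain frequencies $\nu^{(j)}$ that increase by at least $0.4\Lambda_0$ at each step, and we stop when $\nu_2$ is passed. Each arc lies in the image of the preceding one, so a point of the last arc has an orbit that visits all of them. Along this orbit $|p|\le Ch$. Since the $\nu^{(j)}$ are separated from each other and from $\cR$, the total time is at most
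\[
C\sum_j\Bigl(h^{-3}+\frac1{\Delta(\nu^{(j)})}\Bigr)\le\frac C{\Lambda_0}\Bigl(h^{-3}+h^{-2}\log\frac1{\Lambda_0}\Bigr)\le h^{-C}e^{a_*/h}.
\]
In the box the coordinate $\nu$ differs from $\hat\nu(x,y)$ by $O(h)$, and the averaging change moves real points by $O(h^2)$. Proposition~\ref{prop:main} is proved.

\section{Verification of the hypotheses for the planet}\label{sec:verify}

\subsection{The averaged potential and the profile}

Put $\mathsf c=\cos(I/2)$ and, in this section, $\mathsf s=\sin(I/2)$. The bracket in~\eqref{eq:dA} equals
\[
\sin\vartheta\,\Im\bigl[e^{i\varphi}(\mathsf c^2e^{-i\psi}+\mathsf s^2e^{i\psi})\bigr]-\cos\vartheta\sin I\sin\psi .
\]
It is odd in $(\varphi,x,\theta)$ and changes sign under $x\mapsto x+\pi$. So $V$ has the form required in Section~\ref{sec:res}. It keeps this form if we shift $q$ by $\pi$ or $x$ by $\pi/2$.

Let $X^j_k(\mu)=\av{\rho^{-3}e^{ijf-ik\theta}}$ be the Hansen coefficients. They are real, and $X_0^{\pm2}=0$. Squaring the bracket and averaging, we get
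\begin{equation}\label{eq:Vbar}
\bar V=V_0-\Re(P_1e^{iq})-\Re(P_2e^{2iq}),
\end{equation}
where $\cos I=y/m$ and
\begin{align*}
V_0&=X^0_0\bigl[\tfrac14\sin^2J\,(1+\cos^2I)+\tfrac12\cos^2J\sin^2I\bigr],\\
P_1&=\sin J\cos J\sin I\,\bigl[\mathsf c^2X_m^2e^{2ix}-X_m^0\cos I-\mathsf s^2X_m^{-2}e^{-2ix}\bigr],\\
P_2&=\tfrac12\sin^2J\,\bigl[\mathsf c^4X_{2m}^2e^{2ix}+2\mathsf c^2\mathsf s^2X_{2m}^0+\mathsf s^4X_{2m}^{-2}e^{-2ix}\bigr].
\end{align*}
Before averaging, the coefficient of $e^{-2iq}$ is
\[
V^{[-2]}=-\tfrac14\sin^2\vartheta\,\rho^{-3}e^{-2im\theta}\bigl(\mathsf c^2e^{i\psi}+\mathsf s^2e^{-i\psi}\bigr)^2 .
\]
It has the form required in (H5), with
\begin{gather*}
\Gamma(\tilde x,\theta)=-\tfrac14\rho^{-3}e^{-2im\theta}\cos^2(f-\tilde x),\\
\Phi_p=\frac i2\log\frac{(G^2-L^2)(G^2-y^2)}{G^4},\qquad\Phi_y=\frac i2\log\frac{G+y}{G-y}.
\end{gather*}
The function $\Phi$ exists because both mixed derivatives equal $-iy/(G^2-y^2)$. The profile is
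\begin{equation}\label{eq:profile}
g_{\mu,\tau}=\frac{\rho^{-3}e^{-2im\theta}(e^{if}+\tau e^{-if})^2}{X_{2m}^2+2\tau X_{2m}^0+\tau^2X_{2m}^{-2}} .
\end{equation}
Here $\tau=\tan^2(I/2)$ if we work at $x=0$, and $\tau=-\tan^2(I/2)$ if we work at $x=\pi/2$.

Let $T(z)=\sum_{n\ge1}n^{n-1}z^n/n!$ be the solution of $T=ze^T$, and let $x^j_k$ be the coefficient of $z^k$ in $T^j(1-T)^{-3-j}$. Since $T$ has positive coefficients, $x^2_k>0$ for $k\ge2$ and $x_k^0>0$ for $k\ge0$. In particular $x_2^2=1$, $x^2_4=34$ and $x_2^0=9$.

\begin{lemma}\label{lem:kepler}
As $\mu\to0$ we have $X_k^j=(\mu/2)^{k-j}\bigl(x^j_k+O(\mu^2)\bigr)$. If $\tau$ ranges over a bounded set, then $\chi[g_{\mu,\tau}]\ne0$ for all sufficiently small $\mu>0$.
\end{lemma}

\begin{proof}
Let $E$ be the eccentric anomaly, and put $z=\frac\mu2e^{i\theta}$, $Z=\frac\mu2e^{iE}$. Kepler's equation and the equations of the ellipse read
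\[
Z=z\exp\Bigl(Z-\frac{\mu^2}{4Z}\Bigr),\qquad\rho=1-Z-\frac{\mu^2}{4Z},\qquad\rho e^{\pm if}=\cos E-\mu\pm i\sqrt{1-\mu^2}\,\sin E .
\]
Apply the implicit function theorem to $Z/z$ on the annulus $\mu/4\le|z|\le1/5$, which contains the real values of $\theta$. We get $Z=T(z)+O(\mu^2)$. So $\rho^{-1}$ and $e^{\pm if}$ are holomorphic on this annulus. On its part $|z|\ge1/20$,
\[
\rho=1-T+O(\mu^2),\qquad\frac\mu2\,e^{if}=\frac T{1-T}+O(\mu^2).
\]
Integrating over $|z|=1/10$ gives the formula for $X^j_k$.

Now shift $\theta$ by the imaginary constant that turns $z$ into $e^{i\theta}/10$. In a fixed strip the shifted profile converges, uniformly in $\tau$, to
\[
g_*=\frac{z^{-2m}\,T(z)^2}{x^2_{2m}\,(1-T(z))^5},\qquad z=e^{i\theta}/10 .
\]
Its Fourier coefficients are nonnegative, and $g_*^{[1]}>0$. By Theorem~\ref{thm:stokes}, $\chi[g_*]\ne0$. The continuity of $\chi$ and the shift formula of Lemma~\ref{lem:chi} finish the proof.
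\end{proof}

In the two proofs below we verify (H1)--(H5) over a slightly larger interval of obliquities than the given one. The level curves of $U$ will be as close to horizontal as we wish, so Proposition~\ref{prop:main} and reversibility give the drift.

\subsection{Proof of Theorem~\ref{thm:small}}\label{ss:proof1}

Shift $q$ by $\pi$, and put
\[
a_1=\sin J\cos J\sin I\,\mathsf c^2X^2_m,\qquad b_1=\sin J\cos J\sin I\cos I\,X^0_m,\qquad b_2=\tfrac12\sin^2J\,\mathsf c^4X^2_{2m}.
\]
By Lemma~\ref{lem:kepler}, for small $\mu$ we have $a_1,b_2>0$, $b_1/a_1=O(\mu^2)$ and $b_2/a_1=O(\mu^m)$. With $q'=q+2x$, formula~\eqref{eq:Vbar} becomes
\[
\bar V=V_0+a_1\cos q'-b_1\cos(q'-2x)-b_2\cos(2q'-2x)+O(\mu^4a_1),
\]
uniformly on a fixed complex domain. This gives (H1). At $x=0$ we have $A_1=a_1(1+O(\mu^2))$ and $A_2=b_2(1+O(\mu^2))$, which gives (H4). Lemma~\ref{lem:kepler} gives (H5).

Let $U_0=V_0+a_1$. Then $U=U_0-(b_1+b_2)\cos2x+O(\mu^4a_1)$. To first order the terms odd in $q'$ do not change the area under the separatrix. For the potential $a_1\cos q'-b\cos2q'$ this area is
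\[
\int_0^{2\pi}2\sin\frac{q'}2\,\sqrt{a_1-4b\cos^2\frac{q'}2}\;dq'=8\sqrt{a_1}\,\Bigl(1-\frac{2b}{3a_1}+O\Bigl(\frac{b^2}{a_1^2}\Bigr)\Bigr).
\]
So at a given point $(x,y)$ the area equals
\[
8\sqrt{a_1}\,\Bigl[1-\Bigl(\frac{b_1}{2a_1}+\frac{2b_2}{3a_1}\Bigr)\cos2x+O(\mu^4)\Bigr].
\]
From here on a prime on a coefficient denotes $d/dy$. If $U_0'$ stays away from zero, the level curves of $U$ are $y=\bar y+(b_1+b_2)\cos2x/U_0'+O(\mu^4)$. Substituting, with all coefficients evaluated at $\bar y$, we find
\[
\cA_\nu(x)=8\sqrt{a_1}\,\Bigl[1-\frac{N}{6a_1U_0'}\cos2x+O(\mu^4)\Bigr],\qquad N=3b_1V_0'+b_2(4V_0'+a_1').
\]

Let $\cF$ be the set of obliquities at which the limit as $\mu\to0$ of one of the functions
\[
U_0',\qquad U_0'',\qquad N/(\mu^2a_1)
\]
vanishes. On a compact interval disjoint from $\cF$, hypotheses (H2) and (H3) hold for small $\mu$. It remains to describe $\cF$. In the limit, $V_0'=(3\sin^2J-2)\cos I/(2m)$.

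If $m\ge3$, then $a_1\to0$ and $b_2/(\mu^2a_1)\to0$. The three limits are $V_0'$, $V_0''$ and a positive multiple of $V_0'\cos I$. So $\cF=\{\pi/2\}$.

If $m=2$, then in the limit $a_1=\sin J\cos J\sin I\,\mathsf c^2$ and
\[
N/\mu^2=\tfrac{27}4\sin J\cos J\sin I\cos I\;V_0'+\tfrac{17}4\sin^2J\;\mathsf c^4\,(4V_0'+a_1').
\]
The three limits are rational functions of $\cos I$ and $\sin I$. None vanishes identically, because $a_1'$ and $a_1''$ are unbounded as $I\to0$. So $\cF$ is finite. As $J\to0$ we have $a_1=O(J)$, and the three limits tend, uniformly on compact subsets of $(0,\pi)$, to functions that can vanish only at $\pi/2$. Theorem~\ref{thm:small} is proved.

\subsection{Proof of Theorem~\ref{thm:all}}

\paragraph{The exceptional eccentricities.} The classical expansion $\rho^{-1}=1+2\sum_{k\ge1}\mathrm J_k(k\mu)\cos k\theta$ in Bessel functions has positive coefficients for $0<\mu<1$. Taking its cube, we see that $X_k^0>0$ for all $k$.

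The functions $\rho^{-1}$ and $e^{\pm if}$ are holomorphic in $\mu$ in a connected complex neighborhood of $(0,1)$. So $\chi[g_{\mu,\tau}]$ is holomorphic on the connected set of pairs $(\mu,\tau)$ where the denominator in~\eqref{eq:profile} does not vanish. It is not identically zero, by Lemma~\ref{lem:kepler}. For each $\mu\in(0,1)$ the denominator is a nonzero polynomial in $\tau$. Hence the eccentricities for which $\chi[g_{\mu,\tau}]$ vanishes identically in $\tau$ form a discrete subset of $(0,1)$.

We exclude them, together with the zeros of $X_m^2$, $X_{2m}^2$ and $X_m^2\pm X_m^0$. These zeros are also discrete, by Lemma~\ref{lem:kepler}.

\paragraph{The exceptional obliquities.} Fix one of the remaining $\mu$. Let $\Pi_1$ and $\Pi_2$ be the square brackets in $P_1$ and $P_2$. They do not depend on $J$ and are real at $x=0$ and $x=\pi/2$. Since $\Pi_2(0)+\Pi_2(\pi/2)=4\mathsf c^2\mathsf s^2X^0_{2m}>0$, the larger of these two values is positive. Let $x_I\in\{0,\pi/2\}$ be a point where it is attained. We put into $\cF_\mu$ the value $\pi/2$ and the obliquities of the following four kinds.
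\begin{itemize}
\item $\Pi_2(0)=\Pi_2(\pi/2)$. This is a polynomial equation in $\cos I$ that fails at $I=0$.
\item $\Pi_1$ has a real zero in $x$. This requires $\mathsf c^2X_m^2+\mathsf s^2X_m^{-2}=0$ or $\mathsf c^2X_m^2-\mathsf s^2X_m^{-2}=\pm X^0_m\cos I$. These are affine equations in $\cos I$ that fail at $I=0$.
\item $\partial_x^2|\Pi_1|^2$ vanishes at $x=0$ or at $x=\pi/2$. These two derivatives are polynomials in $\cos I$, equal to $\pm8X_m^2X_m^0\ne0$ at $I=0$.
\item $\chi[g_{\mu,\tau}]=0$ for $\tau=e^{2ix_I}\tan^2(I/2)$. The denominator in~\eqref{eq:profile} equals $\pm\mathsf c^{-4}\Pi_2(x_I)$, which is locally bounded away from zero. So these obliquities have no accumulation point in $(0,\pi)$.
\end{itemize}
Thus $\cF_\mu$ is discrete.

\paragraph{The hypotheses.} Take a compact interval disjoint from $\cF_\mu$. On it $x_I$ is constant, and we move the origin of $x$ to $x_I$. As $J\to0$, we have $|P_1|\asymp J$ and $P_2=O(J^2)$. This gives (H1). After a shift of $q$ by $\pi$, if needed, $A_1=|P_1|$ and $A_2=P_2>0$ at the origin, which gives (H4). Next,
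\[
U=\tfrac12X_0^0\,(1-y^2/m^2)+O(J),
\]
which gives (H2), with level curves $y=\bar y+O(J)$. On such a curve
\[
\cA_\nu(x)=8\sqrt{J\sin I\,|\Pi_1(x)|}\;\bigl(1+O(J)\bigr),
\]
where $\cos I=\bar y/m$ and the remainder is analytic in $x$. This gives (H3). Finally, (H5) holds by the definition of $\cF_\mu$. Theorem~\ref{thm:all} is proved.

\section{Discussion}\label{sec:discussion}

\paragraph{The drift time.} By Neishtadt's averaging theorem~\cite{Nei}, the quantity $p^2/(2h^2)+\bar V$ changes by $O(h)$ during a time $e^{c/h}$, as long as $|p|\le Ch$ and the obliquity stays in a compact subset of $(0,\pi)$. Along our orbits it changes by a fixed amount. So for orbits of this kind the power $\eps^{-1/2}$ in the time bound cannot be improved.

\paragraph{Open questions.}
\begin{enumerate}
\item \emph{Eccentricity tending to zero with $\eps$.} Our threshold $\eps_0$ depends on $\mu$. When $\mu=\eps^c$, as in~\cite{CG94}, hypotheses (H3) and (H4) degenerate in the limit, and the proof does not apply as it stands.
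\item \emph{Reversal of the spin.} For small $\mu$ and $J$ the precession frequency vanishes near $I=\pi/2$, so (H2) fails there. We do not know whether the obliquity can drift across this value.
\item \emph{The exceptional sets.} Can the discrete sets in Theorem~\ref{thm:all} be removed, for instance by using both separatrices?
\item \emph{Higher multipoles.} The full Newtonian potential contains all harmonics in $q$. Our continuation to the singularities uses that $V$ has degree two.
\end{enumerate}

\end{document}
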